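\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\title[GV invariants and Eisenstein series]
{Gopakumar--Vafa invariants of local curves and Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
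\DeclareMathOperator{\mH}{H}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\GV}{GV}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\begin{abstract}
We determine the degree two Gopakumar--Vafa (GV) invariants of every local
curve $\Tot_C(N)$ over a curve $C$ of positive genus, together with the
cohomology groups that they count. No genericity or stability of $N$ is
assumed. As $N$ varies, the GV cohomology forms a perverse sheaf, and we show
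that this sheaf is a metaplectic geometric Eisenstein series with an explicit
theta summand removed. This gives a closed formula for the GV invariants in
terms of the Quot schemes of rank one subsheaves of $N$. For every $2$-rigid
bundle we deduce the GV/GW correspondence in degree two, and we show that the
monodromy of each primitive piece of the GV cohomology is irreducible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation and results}
All varieties are complex, and constructible sheaves have rational
coefficients. Let $C$ be a smooth projective curve of genus $g\geq 1$, and let
$N$ be a rank two bundle on $C$ with $\det N\cong\omega_C$. The Calabi--Yau
(CY) $3$-fold $X=\Tot_C(N)$ is called a \emph{local curve}. Such $3$-folds are
the basic building blocks of curve counting theories \cite{BP08,Par}.

Maulik and Toda \cite{MT} define Gopakumar--Vafa (GV) invariants as Euler
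characteristics of cohomology groups. Let $M$ be the moduli space of stable
one-dimensional sheaves on $X$ with class $\beta$ and Euler characteristic
one. It carries a perverse sheaf of vanishing cycles $\phi_M$ and a
Hilbert--Chow map $\pi\colon M\to\Chow_\beta(X)$. Put
\[
z\coloneqq q+2+q^{-1}.
\]
The \emph{GV cohomology} and the \emph{GV invariants} are defined by
\begin{equation}\label{eq:def}
\GV^i\coloneqq \mH^*_c\bigl(\Chow_\beta(X),\pH^i(\dR\pi_*\phi_M)\bigr),
\qquad
\sum_{i\in\bZ}\chi(\GV^i)\,q^i=\sum_{h\geq0}n_{h,\beta}\,z^h .
\end{equation}
Compact supports do not affect the Euler characteristics. The two gradings on
$\bigoplus_i\GV^i$ correspond to the two spins of BPS states in \cite{GV}.
The expected relation with Gromov--Witten (GW) theory is as follows.

\begin{conj}[\cite{GV,MT}]\label{conj}
If the moduli spaces of curves involved are proper, then
\[
\sum_{h,\beta}\GW_{h,\beta}\,\lambda^{2h-2}t^\beta
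=\sum_{h,\beta}\sum_{m\geq1}\frac{n_{h,\beta}}{m}
\Bigl(2\sin\frac{m\lambda}{2}\Bigr)^{2h-2}t^{m\beta}.
\]
\end{conj}

From now on $\beta=2[C]$, and we write $\GV^i(N)$ and $n_h(N)$. Davison and
Koseki \cite{DK} computed $n_h(N)$ for general $N$ when $g=2$, and Xing
\cite{Xing} did so for general $N$ in all genera. These computations do not
identify the groups $\GV^i(N)$, and the numbers $n_h(N)$ jump when $N$
specialises. We determine both for all $N$.

Let $\Quot_d(N)$ be the projective scheme of rank one subsheaves $S\subset N$
of degree $d$, and put
\[
Q_N(q)\coloneqq\sum_{d\in\bZ}\chi(\Quot_d(N))\,q^d,
\qquad \epsilon\coloneqq(-1)^{h^0(N)}.
\]
Here $\chi$ is the ordinary topological Euler characteristic. The series $Q_N$
is a polynomial in $z$ (Lemma \ref{lem:sym}).

\begin{thm}\label{thm:num}
For every rank two bundle $N$ with $\det N\cong\omega_C$, we have
\[
\sum_{h\geq0}n_h(N)z^h
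=\epsilon(-1)^{g-1}z^{2g-1}Q_N(q)
-\frac{z^{2g-1}+\epsilon\,z^g(4-z)^{g-1}}{2}.
\]
\end{thm}

This formula is obtained from an isomorphism. In Definition \ref{def:eis} we
construct a complex $\mcE_d$ on $\Quot_d(N)$. On the locus of subbundles it is
$\mcL[g-1-2d]$, where $\mcL$ is a rank one local system with monodromy $\pm1$.
Its stalk at $S$ is one-dimensional if the zero divisor of $S\to N$ is
divisible by two, and vanishes otherwise. We write $C^{(n)}$ for the $n$th
symmetric power of $C$, which is empty for $n<0$. The orientation used to
define $\phi_M$ is specified in Section \ref{sec:chart}.

\begin{thm}\label{thm:coh}
For every $N$, there are graded vector spaces $G^i(N)\cong G^{-i}(N)$ with
\begin{equation}\label{eq:jac}
\GV^i(N)\cong\bigoplus_{m=0}^{2g}\wedge^m\mH^1(C)\otimes
G^{i+g-m}(N)\,[-h^0(N)],
\end{equation}
where $\wedge^m\mH^1(C)$ is placed in degree zero. For $i\geq0$ and
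$d=i+1-g$, they are determined by
\[
\mH^*(\Quot_d(N),\mcE_d)\cong
\begin{cases}
G^i(N)\oplus\mH^*(C^{(-d)})[-d-h^0(N)] & (i\equiv h^0(N)\bmod 2),\\
G^i(N) & (\text{otherwise}).
\end{cases}
\]
\end{thm}

We prove this in families, as an isomorphism of complexes on a space
parametrising the bundles $N$ (Theorem \ref{thm:main}). The left hand side is
then a geometric Eisenstein series for the metaplectic cover of
$\mathrm{SL}_2$, and the extra summand is a multiple of a theta sheaf.

Recall that $N$ is \emph{$2$-rigid} if $\mH^0(l^*N)=0$ for all stable maps $l$
to $C$ of degree two \cite{BP06}. In this case all stable maps to $X$ of
degree at most two land in the zero section, so GW invariants are defined.

\begin{thm}\label{thm:rigid}
Let $N$ be any $2$-rigid bundle.
\begin{enumerate}
\item Conjecture \ref{conj} holds for $\Tot_C(N)$ in the class $2[C]$.
\item Each $G^i(N)$ is concentrated in degree zero. For $d\geq1$, we have
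\[
G^{d+g-1}(N)\cong\IH^{g-1-2d}(\Quot_d(N),\mcL).
\]
\item For $i\geq0$, we have
$G^i(N)\cong G^i_{\mathrm{prim}}(N)\oplus G^{i+2}(N)$. The space
$G^i_{\mathrm{prim}}(N)$ is zero or is the fibre of an irreducible local
system on a Zariski open neighbourhood of $N$ in the space of extensions
\eqref{eq:ext}.
\end{enumerate}
\end{thm}

\subsection{Strategy of the proofs}
We begin, as in \cite{DK}, by writing $N$ as an extension of a line bundle $L$
of large degree by $\omega_C\otimes L^{-1}$. The extension class is a linear
function $f$ on the traceless Hitchin base $B=\mH^0(L^2)$. The GV cohomology
is obtained by applying the vanishing cycle functor $\phi_f$ to certain
perverse sheaves $P_n$ on $B$. Doing this for all $f$ at once amounts to taking
the Fourier transform of $P_n$, which we compute in two steps.
\begin{enumerate}
\item We construct a simple perverse sheaf on $B\times C^{(n)}$ whose direct
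image on $B$ is the sum of $P_n$ and an explicit complex supported on the cone
of squares. This holds over the whole of $B$, including the non-reduced
spectral curve.
\item This simple sheaf is pulled back from the vector bundle over $C^{(n)}$
with fibres $\mH^0(L^2|_D)$. Its Fourier transform is therefore supported on
the pairs $(f,D)$ for which $L(-D)$ lifts to $N$. These pairs form the
universal Quot scheme.
\end{enumerate}

\begin{rmk}
We prove nothing about the classes $r[C]$ with $r\geq3$. The first step uses
the smoothness of relative Hilbert schemes of spectral curves, for all lengths
up to the dimension of the Prym variety. Our proof of this is special to
$r=2$.
\end{rmk}

\subsection{Relation to previous work}
The closest results are the following.
\begin{itemize}
\item Davison and Koseki \cite{DK} proved Theorem \ref{thm:rigid}(1) for
general $N$ when $g=2$, and for extremal $h$ when $g>2$.
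\item Xing \cite{Xing} proved it for general $N$ and all $g\geq2$. For special
extension classes, \cite{Xing} also gives the coefficient $n_g(N)$ and an
example in genus two.
\item For a different class of CY $3$-folds, namely local del Pezzo surfaces,
Zhao \cite{Zhao} proved the correspondence between GV invariants and stable
pairs.
\end{itemize}
The first two papers integrate Euler characteristics over a hyperplane in $B$
and use the known cohomology of rank two Higgs moduli spaces. We use neither
of these computations.

The idea that class numbers of quadratic orders are Fourier coefficients of a
half-integral weight Eisenstein series goes back to Zagier \cite{Zag}.
Lysenko \cite{Ly1,Ly2} constructed metaplectic geometric Eisenstein series and
studied their Whittaker coefficients. In the $\ell$-adic setting, the stalk
formula in Proposition \ref{prop:small} and the Fourier duality in Proposition
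\ref{prop:four} are due to him; see also \cite{Saw} for the sheaves involved.
We include short proofs in our setting. Related Fourier transforms appear in
\cite{CVX} for hyperelliptic curves, and in \cite{Ion} for cyclic spectral
curves.

Our treatment of reducible spectral curves follows the method of Migliorini,
Shende and Viviani \cite{MS,MSV}: supports are bounded by a tangent space
calculation, and multiplicities are found from weights at a nodal curve. What
is new here is the identification of the GV cohomology of all local curves with
Eisenstein series, and its consequences.

\subsection{Plan of the paper}
Section \ref{sec:pre} reduces the problem to a Fourier transform. Section
\ref{sec:hilb} carries out the first step above. Theorems \ref{thm:num} and
\ref{thm:coh} are proved in Section \ref{sec:all}, and Theorem
\ref{thm:rigid} in Section \ref{sec:rigid}. Appendix \ref{sec:GW} contains the
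GW formula that we compare with.

\section{Preliminaries}\label{sec:pre}
Intersection complexes are normalised to be perverse, and $\phi_f$ is
normalised to preserve perversity. For a smooth variety $Y$, we put
$\IC_Y=\bQ_Y[\dim Y]$.

\subsection{Twisted Higgs bundles}\label{sec:chart}
Fix a line bundle $L$ of degree $\ell\geq5g$, and put
\[
B\coloneqq\mH^0(L^2),\qquad b\coloneqq\dim B=2\ell+1-g,
\qquad k\coloneqq\ell+g-1 .
\]
By Serre duality, each $f\in B^\vee$ defines an extension
\begin{equation}\label{eq:ext}
0\to\omega_C\otimes L^{-1}\to N_f\to L\to0 .
\end{equation}
Any given $N$ arises in this way when $\ell$ is large, because a globally
generated rank two bundle on a curve has a nowhere vanishing section.

Let $M_L$ be the smooth moduli space of stable pairs
$(E,\varphi\colon E\to E\otimes L)$ of rank two and degree one. Write
$\varphi=t\cdot\mathrm{id}+\varphi_0$ with $\varphi_0$ traceless. The Hitchin
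map is
\[
\mathbf{h}\colon M_L\to\mH^0(L)\times B,\qquad
(E,\varphi)\mapsto(t,a)=\bigl(t,\tfrac12\tr\varphi_0^2\bigr).
\]
We have $f(\frac12\tr\varphi^2)=\tilde f\circ\mathbf{h}$, where
\[
\tilde f(t,a)\coloneqq f(t^2)+f(a).
\]
By Kinjo and Masuda \cite{KM}, together with \cite[Corollary 2.3]{DK}, the
moduli space $M$ for $N_f$ is the critical locus of
$\tilde f\circ\mathbf{h}$. We give $M$ the orientation of this chart, so that
$\phi_M=\phi_{\tilde f\circ\mathbf{h}}\IC_{M_L}$. By \cite[Section 3]{KK},
this is a CY orientation in the sense of \cite{MT}, and the image of $M$ in
the Chow variety is finite over the Hitchin base. As $\mathbf{h}$ is proper,
it follows that
\begin{equation}\label{eq:chart}
\GV^i(N_f)\cong
\mH^*_c\bigl(\mH^0(L)\times B,\ \phi_{\tilde f}\,
\pH^i(\dR\mathbf{h}_*\IC_{M_L})\bigr).
\end{equation}
The need to keep the term $f(t^2)$ in $\tilde f$ was pointed out in
\cite{Xing}. Its contribution is as follows.

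\begin{lem}\label{lem:quad}
Let $q_f(t)=f(t^2)$. Then
\[
\mH^*_c\bigl(\mH^0(L),\phi_{q_f}\IC_{\mH^0(L)}\bigr)\cong\bQ[-h^0(N_f)],
\]
and the involution $t\mapsto-t$ acts on it by $(-1)^{\ell+1-g-h^0(N_f)}$.
\end{lem}
\begin{proof}
The bilinear form of $q_f$ is the connecting map
$\mH^0(L)\to\mH^1(\omega_C\otimes L^{-1})=\mH^0(L)^\vee$ of \eqref{eq:ext}.
Its kernel is $\mH^0(N_f)$. Hence the sheaf of vanishing cycles is
$\IC_{\mH^0(N_f)}$, tensored with the reduced cohomology of a sphere of
dimension $\operatorname{rk}q_f-1$. The antipodal map of this sphere has degree
$(-1)^{\operatorname{rk}q_f}$.
\end{proof}

\subsection{The Hitchin fibration}
For $a\in B$, let $C_a\subset\Tot_C(L)$ be the spectral curve $x^2=a$. It is
smooth of genus $k+g$ when $a$ lies in the open set $B^\circ$ of sections with
simple zeros. The covering involution gives a decomposition
$\mH^1(C_a)=\mH^1(C)\oplus V_a$, where $V$ is a symplectic local system of rank
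$2k$ on $B^\circ$.

\begin{defin}
We put $P_n\coloneqq\IC(B,\wedge^nV)$, with $P_n=0$ for $n<0$, and
\[
G^i(N_f)\coloneqq\mH^*_c(B,\phi_fP_{k-i}).
\]
\end{defin}

The symplectic form gives $P_{k-i}\cong P_{k+i}$, and hence
$G^i\cong G^{-i}$.

\begin{lem}\label{lem:jac}
The isomorphism \eqref{eq:jac} holds. In particular,
\[
\sum_hn_h(N)z^h=\epsilon\,z^g\sum_i\chi(G^i(N))q^i .
\]
\end{lem}
\begin{proof}
Since $\ell>2g-2$, all summands of $\dR\mathbf{h}_*\IC_{M_L}$ have full
support \cite{CL}, \cite[Theorem 0.4]{MaSh}. The fibres of $\mathbf{h}$ over
$\mH^0(L)\times B^\circ$ are torsors under the Jacobians of the curves $C_a$.
Therefore
\[
\pH^i(\dR\mathbf{h}_*\IC_{M_L})\cong
\IC_{\mH^0(L)}\boxtimes\bigoplus_m\wedge^m\mH^1(C)\otimes P_{k+i+g-m}.
\]
Now apply \eqref{eq:chart}, the Thom--Sebastiani theorem \cite{Mas}, and Lemma
\ref{lem:quad}.
\end{proof}

\subsection{Fourier transforms}
A constructible complex on a vector bundle $W\to Y$ is \emph{monodromic} if
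its cohomology sheaves are locally constant along the $\bC^*$-orbits. Let
$\Four$ be the Fourier--Sato transform, shifted by $[\operatorname{rk}W]$. We
use the following properties, for which see \cite[Sections 3.7 and 10.3]{KS}
and \cite{Bry}.
\begin{enumerate}
\item[(F1)] $\Four$ is an equivalence between monodromic perverse sheaves on
$W$ and on $W^\vee$.
\item[(F2)] $\Four$ commutes with external products, with pull back along maps
of bases, and with direct image along proper maps of bases.
\item[(F3)] If $u\colon W_1\to W_2$ is a surjection of bundles with kernel of
rank $m$, then $\Four(u^*P[m])\cong u^\vee_*\Four(P)$.
\end{enumerate}

\begin{lem}\label{lem:stalk}
For a monodromic complex $P$ on $B$ and any $f\in B^\vee$, we have
\[
\Four(P)_f\cong\dR\Gamma_c(B,\phi_fP)[b].
\]
\end{lem}
\begin{proof}
Let $Z=\{\operatorname{Re}f\geq0\}$. By definition, the left hand side is
$\dR\Gamma_c(-Z,P)[b]$. As $P$ is monodromic, we may replace $-Z$ by $Z$. The
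dual of $\dR\Gamma_c(Z,P)$ is $\dR\Gamma_Z(B,\mathbb{D}P)$. The global sections
of a conic complex agree with its stalk at the origin
\cite[Proposition 3.7.5]{KS}, so
\[
\dR\Gamma_Z(B,\mathbb{D}P)\cong(\dR\Gamma_Z\mathbb{D}P)_0
\cong(\phi_f\mathbb{D}P)_0\cong\dR\Gamma(B,\phi_f\mathbb{D}P).
\]
The lemma follows because $\phi_f$ commutes with Verdier duality.
\end{proof}

\section{Hilbert schemes of spectral curves}\label{sec:hilb}
In this section and the next two, we assume $0\leq n\leq k$. Let
$\pi_n\colon H_n\to B$ be the relative Hilbert scheme, with fibres
$\Hilb^n(C_a)$. Let $\Sigma\subset B$ be the image of the finite map
\[
\sigma\colon\mH^0(L)\to B,\qquad s\mapsto s^2 .
\]
The curve $C_a$ is integral exactly when $a\notin\Sigma$. The variety
$\Sigma\setminus\{0\}$ is smooth of codimension $\ell$, and its tangent space
at $s^2$ is $s\cdot\mH^0(L)$.

\subsection{Deformations of subschemes}
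\begin{lem}\label{lem:smooth}
The scheme $H_n$ is smooth of pure dimension $b+n$.
\end{lem}
\begin{proof}
By completing the square, we identify $\mH^0(L)\times H_n$ with the scheme of
triples $(Z,a_1,a_2)$, where $Z\in\Hilb^n(\Tot_C L)$ and
$a_j\in\mH^0(L^j)$, such that $x^2+a_1x+a_2$ vanishes on $Z$. It lies over the
open set $U\subset\Hilb^n(\Tot_CL)$ on which the map of $\mcO_C$-modules
\[
(1,x)\colon\mcO_C\oplus L^{-1}\to\mcO_Z
\]
is surjective. The variety $U$ is smooth of dimension $2n$.

For $Z\in U$, the kernel $I$ of this map is an extension of $L^{-1}(-D_1)$ by
$\mcO_C(-D_0)$, with $\deg D_0+\deg D_1=n$. Multiplication by $x$ shows that
$D_1\leq D_0$. Since $\ell\geq5g$, both $2\ell-n$ and $\ell-n/2$ exceed
$2g-2$. Hence $\mH^1(I\otimes L^2)=0$, and
$\mH^0(L^2)\oplus\mH^0(L)\to\mH^0(L^2|_Z)$ is surjective. So
$\mH^0(L)\times H_n$ is an affine bundle of rank $h^0(L)+b-n$ over $U$.
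\end{proof}

We next describe the subschemes of $C_a$ lying over one point of $C$. Choose a
local coordinate $w$ and a trivialisation of $L$. The ring
$\bC[[w]][x]/(x^2-a)$ is free over $\bC[[w]]$ with basis $1,x$. Write a
submodule in triangular form and require it to be stable under $x$. This shows
that the ideals of finite colength are the submodules
\begin{equation}\label{eq:ideal}
w^j\langle x-c,\ w^\nu\rangle,\qquad j,\nu\geq0,\qquad
c^2\equiv a \pmod{w^\nu}.
\end{equation}
The colength is $2j+\nu$. The ideal determines $j$, $\nu$, and $c$ modulo
$w^\nu$.

\begin{lem}\label{lem:tangent}
At every point of $H_n$ over $a=s^2$, the image of $d\pi_n$ contains
$s\cdot\mH^0(L)$.
\end{lem}
\begin{proof}
We must lift a subscheme along a first order deformation of $a$ by a multiple
of $s$. This is a local problem, so consider the ideal \eqref{eq:ideal}. Put
$u=w^\nu$ and write $a=c^2+uv$.

For any first order deformation of $c,u,v$, the submodule
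$w^j\langle x-c,u\rangle$ is an ideal on the curve $x^2=c^2+uv$. The quotient
is flat, since it is the cokernel of a square matrix whose reduction is
injective. We can therefore deform $a$ by any element of the ideal
$J=(c,u,v)\subset\bC[[w]]$. Finally $s^2\in J^2$, and so $s\in J$.
\end{proof}

\subsection{The Kummer sheaf}
Let $R_n\to C^{(n)}$ be the rank $n$ vector bundle with fibres
$\mH^0(L^2|_D)$. Since $2\ell-n>2g-2$, restriction to $D$ is a surjection of
bundles
\[
\mathrm{ev}\colon B\times C^{(n)}\to R_n .
\]
The \emph{defect} of $(D,\alpha)\in R_n$ is the largest divisor $E\leq D$ on
which $\alpha$ vanishes.

On the locus of defect zero, the norm of $\alpha$ is a non-zero element of the
square of the line $\bigotimes_{y\in D}L_y$, where points are counted with
multiplicity. Its square roots form a double cover. Let $\mcK_n$ be the
associated rank one local system, and put
\[
K_n\coloneqq\IC(R_n,\mcK_n),\qquad
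\widetilde K_n\coloneqq\mathrm{ev}^*K_n[b-n],\qquad
F_n\coloneqq\dR\,\mathrm{pr}_{B*}\widetilde K_n .
\]
These complexes are Verdier self-dual. They are equivariant for the action of
$\lambda\in\bC^*$ by multiplication by $\lambda^2$, and $\lambda=-1$ acts by
$(-1)^n$. In particular, they are monodromic with monodromy $(-1)^n$.

Choose a coordinate $w$ and a trivialisation of $L$ on an analytic
neighbourhood of $D$. Nearby points of $R_n$ are then pairs of polynomials
\begin{equation}\label{eq:coord}
(p,r),\qquad p\text{ monic of degree }n,\quad\deg r<n .
\end{equation}
The defect is $\gcd(p,r)$, and $\mcK_n$ is defined by the square roots of the
resultant $\Res(p,r)$.

\begin{prop}\label{prop:small}
\begin{enumerate}
\item We have
\[
\dR\pi_{n*}\IC_{H_n}\cong
\bigoplus_{j=0}^nF_j\otimes\mH^*(C^{(n-j)})[n-j].
\]
\item At a point with defect $E$, the stalk of $K_n[-2n]$ is $\bQ[-\deg E]$ if
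$E$ is divisible by two, and is zero otherwise.
\item We have $\dim\pi_n^{-1}(0)\leq n$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho\colon H_n\to B\times C^{(n)}$ be the proper map that pushes the cycle
of a subscheme forward to $C$. Its fibre over $(a,D)$ is a product over the
points $y$ of $D=\sum n_yy$. By \eqref{eq:ideal}, the factor at $y$ is
stratified by the varieties
\[
A_\nu=\{c \bmod w^\nu : c^2\equiv a\},\qquad\nu=n_y,\ n_y-2,\ \dots
\]
Let $v\leq\infty$ be the order of $a$ at $y$. If $\nu\leq v$, then $A_\nu$ is
an affine space of dimension $\lfloor\nu/2\rfloor$. If $\nu>v$, then $A_\nu$ is
empty for odd $v$, and consists of two affine spaces of dimension $v/2$ for
even $v$.

Thus the fibres of $\rho$ are paved by affine spaces. The fibre over a point
with defect $E=\sum e_yy$ has dimension at most $\sum\lfloor e_y/2\rfloor$.
Part (3) follows, because $1+\lfloor m/2\rfloor\leq m$ for $m\geq1$.

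The locus where the defect has given multiplicities $e_y>0$ has codimension
$\sum(2e_y-1)$. For $E\neq0$, this is greater than
$2\sum\lfloor e_y/2\rfloor$. So $\rho$ is small, and by Lemma
\ref{lem:smooth} the complex $\dR\rho_*\IC_{H_n}$ is the intersection complex
of its generic local system. A general fibre of $\rho$ is the set of square
roots of $a|_D$. The functions on this set decompose into lines indexed by the
subsets of $D$. Let
\[
\mathrm{add}\colon B\times C^{(j)}\times C^{(n-j)}\to B\times C^{(n)}
\]
be the addition map. It is finite, so it preserves intersection complexes, and
we obtain
\begin{equation}\label{eq:rho}
\dR\rho_*\IC_{H_n}\cong\bigoplus_{j=0}^n
\mathrm{add}_*\bigl(\widetilde K_j\boxtimes\IC_{C^{(n-j)}}\bigr).
\end{equation}
Pushing forward to $B$ gives (1).

Let $\kappa(D)$ be the Poincar\'e polynomial, in the variable $\tau$, of the
stalk of $K_n[-2n]$ at $(D,a|_D)$. By \eqref{eq:rho}, the Poincar\'e polynomial
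of $\rho^{-1}(a,D)$ is $\sum_{D'\leq D}\kappa(D')$. By M\"obius inversion,
$\kappa(D)$ is a product over the points of $D$. The factor at $y$ is the
coefficient of $u^{n_y}$ in
\[
\frac{1-u}{1-u^2}\sum_{\nu\geq0}[A_\nu]u^\nu ,
\]
where an affine space of dimension $m$ counts as $\tau^{2m}$. From the
description of $A_\nu$, this series equals
\begin{equation}\label{eq:local}
\sum_{j<e}(\tau u)^{2j}+\frac{(\tau u)^{2e}}{1-u}\quad(v=2e),
\qquad
\sum_{2j<v}(\tau u)^{2j}\quad(v\text{ odd or }v=\infty).
\end{equation}
So the factor at $y$ is $\tau^{e_y}$ if $e_y=\min(n_y,v)$ is even, and is zero
otherwise. This proves (2).
\end{proof}

\subsection{The contribution of the squares}
Let $\Theta_n$ be the summand of $\sigma_*\IC_{\mH^0(L)}$ on which
$s\mapsto-s$ acts by $(-1)^n$. It is the intersection complex of a rank one
local system on $\Sigma\setminus\{0\}$.

\begin{thm}\label{thm:support}
There is an isomorphism of complexes on $B$:
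\[
F_n\cong P_n\oplus\bigl(\Theta_n\otimes\mH^*(C^{(n-\ell)})[n-\ell]\bigr).
\]
\end{thm}
\begin{proof}
By Proposition \ref{prop:small}(1), $F_n$ is a summand of
$\dR\pi_{n*}\IC_{H_n}$. By the decomposition theorem, it is a sum of shifted
simple perverse sheaves.

\smallskip\noindent\emph{Step 1: integral curves.}
Over $B^\circ$, Macdonald's formula for symmetric powers gives
\[
\mH^*(C_a^{(n)})\cong\bigoplus_j\wedge^jV_a[-j]\otimes\mH^*(C^{(n-j)}).
\]
Comparing with Proposition \ref{prop:small}(1), we find by induction on $n$
that $F_n|_{B^\circ}\cong\wedge^nV[b]$.

For a family of integral locally planar curves whose relative Hilbert scheme is
smooth, every summand of the direct image of the constant sheaf has full
support \cite[Theorem 1]{MS}; see also \cite{MY}. This applies over
$B\setminus\Sigma$. Hence $F_n\cong P_n\oplus T_n$, where $T_n$ is self-dual
and supported on $\Sigma$.

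\smallskip\noindent\emph{Step 2: the non-reduced curve.}
Suppose that $T_n$ has a summand supported at the origin. By self-duality, the
stalk $(F_n)_0$ then has cohomology in some degree $\geq0$. By Proposition
\ref{prop:small}(3), this stalk lies in degrees at most $2n-(b+n)$. This is
negative because $n\leq k<b$, so there is no such summand.

\smallskip\noindent\emph{Step 3: reducible curves.}
A covector in the singular support of $\dR\pi_{n*}\IC_{H_n}$ annihilates the
image of $d\pi_n$ at some point of the fibre \cite[Proposition 5.4.4]{KS}. By
Lemma \ref{lem:tangent}, the singular support of $T_n$ away from the origin is
contained in the conormal bundle of $\Sigma\setminus\{0\}$. Hence the
cohomology sheaves of $T_n$ are local systems on $\Sigma\setminus\{0\}$
\cite[Propositions 5.4.4 and 5.4.5]{KS}.

The fundamental group of
$\Sigma\setminus\{0\}=(\mH^0(L)\setminus\{0\})/\pm1$ has order two. It is
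generated by the loop $e^{i\vartheta}a$, which acts on $F_n$ by $(-1)^n$.
Together with Step 2, this gives $T_n\cong\Theta_n\otimes W_n$ for a graded
vector space $W_n$.

\smallskip\noindent\emph{Step 4: the multiplicity.}
Take $a=s^2$, where $s$ has $\ell$ simple zeros. Then $C_a$ consists of two
copies of $C$ meeting in $\ell$ nodes. We compare stalks at $a$, using mixed
Hodge modules \cite{Sai} and the weight polynomial
\[
\sum_{j,m}(-1)^{j+m}\dim(\Gr^W_m\mH^j)\,\tau^m .
\]
Throughout this step, we shift the complexes with index $n$ by $[-b-n]$ and form
generating series in $u^n$ modulo $u^{k+1}$. Put
\[
\Delta=(1-u)(1-\tau^2u),\qquad Z_C=(1+\tau u)^{2g}/\Delta .
\]
Then $Z_C$ is the series of the symmetric powers of $C$. By \eqref{eq:local}
with $v=2$, the punctual Hilbert schemes of a node have series
$(\Delta+\tau^2u)/(1-u)^2$. So the series of $\Hilb^n(C_a)$ is
\begin{equation}\label{eq:hilb}
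Z_C^2\,(\Delta+\tau^2u)^\ell .
\end{equation}

Since $\mH^1(L)=0$, the nodes are smoothed independently in $B$. Thus
$B\setminus B^\circ$ is a normal crossing divisor with $\ell$ branches near
$a$. The limit mixed Hodge structure on $V$ has graded pieces of dimensions
$\ell-1$, $2g$, $\ell-1$ in weights $0,1,2$. The weight zero part is spanned by
the vanishing cycles $\delta_1,\dots,\delta_\ell$. With suitable signs, the
only relation among them is $\sum\delta_j=0$.

The logarithm $\nu_j$ of the $j$th monodromy acts on $\wedge^*V$, up to sign,
by contraction with $\langle-,\delta_j\rangle$ followed by multiplication by
$\delta_j$. For $I\subset\{1,\dots,\ell\}$, put $\nu_I=\prod_{j\in I}\nu_j$.
By \cite{CKS} and \cite[Section 3]{Sai}, the stalk of $P_n[-b]$ at $a$, with
its weights, is computed by a complex whose term in degree $m$ is
\[
\bigoplus_{|I|=m}\im(\nu_I\colon\wedge^nV\to\wedge^nV)(-m).
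\]
If $|I|=\ell$, then $\nu_I=0$. Otherwise the $\delta_j$ with $j\in I$ form a
basis of an isotropic subspace $V_I$, and the image of $\nu_I$ on $\wedge^*V$
is $\det V_I\otimes\wedge^*(V_I^\perp/V_I)$. The series of the stalks of the
$P_n$ is therefore
\begin{equation}\label{eq:IC}
\sum_{|I|<\ell}(\tau^2u)^{|I|}(1+\tau u)^{2g}\Delta^{\ell-1-|I|}
=Z_C\bigl((\Delta+\tau^2u)^\ell-(\tau^2u)^\ell\bigr).
\end{equation}

The decomposition of $\dR\pi_{n*}\bQ$ by supports lifts to Hodge modules. By
Macdonald's formula, the part with full support contributes $Z_C$ times
\eqref{eq:IC}. Subtracting from \eqref{eq:hilb}, we see that the part supported
on $\Sigma$ contributes $Z_C^2(\tau^2u)^\ell$.

This part is pure of weight zero and is locally constant on the smooth variety
$\Sigma\setminus\{0\}$. So the weight polynomial of its stalk is its
Poincar\'e polynomial. By Proposition \ref{prop:small}(1), the Poincar\'e
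series of the stalks of $T_n[-b-n]$ is $Z_C(\tau^2u)^\ell$. In other words,
\[
(T_n)_a\cong\mH^*(C^{(n-\ell)})[b+n-2\ell].
\]
Since $(\Theta_n)_a=\bQ[b-\ell]$, we conclude that
$W_n\cong\mH^*(C^{(n-\ell)})[n-\ell]$.
\end{proof}

\section{Arbitrary local curves}\label{sec:all}
\subsection{The universal Quot scheme}
By the residue pairing, a point of the dual bundle $R_n^\vee$ is a pair
$(D,\xi)$ with $\xi\in\mH^0(\omega_C\otimes L^{-2}(D)|_D)$. We define its
defect as for $R_n$. The transpose of $\mathrm{ev}$ embeds $R_n^\vee$ in
$B^\vee\times C^{(n)}$, so the projection
\[
p_n\colon R_n^\vee\to B^\vee
\]
is proper. Put $d=\ell-n$, so that $1-g\leq d\leq\ell$.

\begin{lem}\label{lem:quot}
The fibre $p_n^{-1}(f)$ is $\Quot_d(N_f)$. The defect of the point
corresponding to $S\subset N_f$ is the zero divisor of $S\to N_f$.
\end{lem}
\begin{proof}
A pair $(f,D)$ lies in $R_n^\vee$ if and only if $f$ annihilates
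$\mH^0(L^2(-D))$. By Serre duality, this says that $L(-D)\to L$ lifts to $N_f$.

As $d>2g-2-\ell$, a line bundle of degree $d$ has no non-zero map to
$\omega_C\otimes L^{-1}$. So the lift is unique, and every subsheaf of rank one
and degree $d$ is such a lift. These arguments work over any base scheme, and
prove the first claim.

Let $E\leq D$. The lift vanishes on $E$ exactly when $L(-D+E)$ also lifts. This
happens when $\xi$ factors through $\mH^0(L^2|_{D-E})$, that is, when $\xi$
vanishes on $E$.
\end{proof}

If $(D,\xi)$ has defect zero, the quadratic form $c\mapsto\xi(c^2)$ on
$\mH^0(L|_D)$ is non-degenerate. Its two volume forms of norm one define a
double cover of this locus. Let $\mcL$ be the associated rank one local system.

\begin{defin}\label{def:eis}
We put
\[
\Eis_d\coloneqq\dR p_{n*}\IC(R_n^\vee,\mcL),\qquad
\mcE_d\coloneqq\IC(R_n^\vee,\mcL)[-b]\big|_{\Quot_d(N_f)} .
\]
\end{defin}

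The map $p_n$ is Drinfeld's compactification of the space of line subbundles of
the $N_f$, and $\Eis_d$ is the counterpart on $B^\vee$ of the Eisenstein series
of \cite{Ly1,Ly2}. Our proofs use only the definition above.

\begin{prop}\label{prop:four}
We have $\Four(K_n)\cong\IC(R_n^\vee,\mcL)$. Analytically locally over
$C^{(n)}$, there is an isomorphism $R_n^\vee\cong R_n$ which preserves defects
and identifies this sheaf with $K_n$.
\end{prop}
\begin{proof}
By (F1), $\Four(K_n)$ is simple. So it is enough to identify it over the
reduced divisors.

For $n=1$, the sheaf $K_1$ is the shifted odd part of the direct image of the
constant sheaf under the squaring map $L\to L^2$. By the calculation of Lemma
\ref{lem:quad} in one variable, its transform is the corresponding sheaf for
$L^{-1}\to L^{-2}$. On unshifted sheaves, the unshifted transform raises the
cohomological degree by one.

After ordering the points of $D$, the local system $\mcK_n$ becomes
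$\mcK_1^{\boxtimes n}$, with its usual action of the symmetric group. By (F2),
its transform is generically the local system of square roots of the product
$\prod\xi_j$ of the residues of $\xi$. Because of the odd shift, the Koszul
rule twists the action of the symmetric group by the sign character. The line
$\det\mH^0(L|_D)$ is $\bigotimes L_y$ twisted by the same character, and the
discriminant of $c\mapsto\xi(c^2)$ is $\prod\xi_j$. So this local system is
$\mcL$.

In the coordinates \eqref{eq:coord}, write $\xi=r\,dw/p$. The residue form
given by $dw/p$ has determinant $\pm1$ in the basis $1,w,\dots,w^{n-1}$. Hence
the discriminant of $c\mapsto\xi(c^2)$ is $\pm\Res(p,r)$, which gives the
second claim.
\end{proof}

\subsection{GV cohomology}
\begin{thm}\label{thm:main}
For $1-g\leq d\leq\ell$, there is an isomorphism of complexes on the space of
extensions $B^\vee$:
\[
\Eis_d\cong\Four(P_{\ell-d})\oplus
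\bigl(\Four(\Theta_{\ell-d})\otimes\mH^*(C^{(-d)})[-d]\bigr).
\]
\end{thm}
\begin{proof}
By (F2), (F3) and Proposition \ref{prop:four}, we have
$\Four(F_n)\cong\Eis_d$. Now apply $\Four$ to Theorem \ref{thm:support}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coh}]
The first assertion is Lemma \ref{lem:jac}. For $i>k$, both sides of the second
assertion vanish. For $0\leq i\leq k$, put $n=k-i$, so that
$d=\ell-n=i+1-g$.

Take the stalk of Theorem \ref{thm:main} at $f$ and shift it by $[-b]$. By
proper base change, the left hand side gives $\mH^*(\Quot_d(N),\mcE_d)$. By
Lemma \ref{lem:stalk}, $\Four(P_n)$ gives $G^i(N)$. By Lemmas \ref{lem:stalk}
and \ref{lem:quad}, $\Four(\Theta_n)$ gives $\bQ[-h^0(N)]$ if
$n\equiv\ell+1-g-h^0(N)\bmod2$, and zero otherwise. This congruence is
equivalent to $i\equiv h^0(N)\bmod 2$.
\end{proof}

\subsection{GV invariants}
\begin{lem}\label{lem:sym}
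The series $Q_N(q)$ is a Laurent polynomial, invariant under $q\mapsto q^{-1}$.
\end{lem}
\begin{proof}
The fibre of $\Quot_d(N)\to\Pic^d(C)$ over $S$ is the projective space of
$\mH^0(N\otimes S^{-1})$. Hence
\[
\chi(\Quot_d(N))=\int_{\Pic^d(C)}h^0(N\otimes S^{-1})\,d\chi .
\]
As $N^\vee\otimes\omega_C\cong N$, the Riemann--Roch theorem gives
\[
h^0(N\otimes S^{-1})-h^0(N\otimes S)=-2d .
\]
Since $\chi(\Pic^d(C))=0$, we get $\chi(\Quot_d(N))=\chi(\Quot_{-d}(N))$.
Finally, $\Quot_d(N)$ is empty for large $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:num}]
Let $\Sub_d\subset\Quot_d(N)$ be the locus of subbundles, and put
$A(q)=\sum_d\chi(\Sub_d)q^d\in\bZ((q^{-1}))$. A subsheaf is determined by its
saturation and its zero divisor. Since
$\sum_m\chi(C^{(m)})u^m=(1-u)^{2g-2}$, we have
\[
Q_N(q)=A(q)(1-q^{-1})^{2g-2}.
\]
By Propositions \ref{prop:small}(2) and \ref{prop:four}, a stalk of $\mcE_d$
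has Euler characteristic $(-1)^{g-1}$ if the zero divisor is divisible by two,
and vanishes otherwise. So for $d\geq1-g$, the number
$\chi(\Quot_d(N),\mcE_d)$ is the coefficient of $q^{d+g-1}$ in
\[
(-q)^{g-1}A(q)(1-q^{-2})^{2g-2}=(-z)^{g-1}Q_N(q).
\]
The extra summands in Theorem \ref{thm:coh} contribute the coefficients of
\[
\epsilon\sum_{i\equiv h^0(N)}\binom{2g-2}{g-1-i}q^i
=\frac{\epsilon z^{g-1}+(4-z)^{g-1}}{2}.
\]
Therefore the two sides of
\[
\sum_i\chi(G^i(N))q^i
=(-z)^{g-1}Q_N(q)-\frac{\epsilon z^{g-1}+(4-z)^{g-1}}2
\]
have the same coefficient of $q^i$ for every $i\geq0$. Both sides are invariant
under $q\mapsto q^{-1}$, so they are equal. We conclude by Lemma
\ref{lem:jac}.
\end{proof}

\begin{ex}
\begin{enumerate}
\item For $h<2g-1$, the invariant $n_h(N)$ depends only on $g$ and $\epsilon$.
In particular $n_g(N)=-\epsilon\,2^{2g-3}$ for $g\geq2$, in agreement with
\cite[(6.2)]{Xing}.
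\item Suppose that $N$ has a destabilising line subbundle of degree $s>g-1$.
Then $\Quot_s(N)$ is a point, and $\Quot_d(N)$ is empty for $d>s$. So the last
non-zero invariant is $n_{2g-1+s}(N)=\epsilon(-1)^{g-1}$.
\item Let $N=S\oplus(\omega_C\otimes S^{-1})$ with $\deg S=g-1+m$. Counting
torus fixed subsheaves gives $Q_N=(q^m+q^{-m})(z-4)^{g-1}$.
\end{enumerate}
\end{ex}

\section{Rigid local curves}\label{sec:rigid}
\subsection{Very stable bundles}
We call $N$ \emph{very stable} if $\mH^0(S^2)=0$ for every line subbundle
$S\subset N$. This is Drinfeld's condition that $N$ has no non-zero nilpotent
Higgs field \cite{Lau}. Its relation to rigidity is implicit in \cite{BP06}.
Let $B^\vee_{\mathrm{vs}}\subset B^\vee$ be the set of $f$ for which $N_f$ is
very stable.

\begin{lem}\label{lem:vs}
Every $2$-rigid bundle is very stable. The set $B^\vee_{\mathrm{vs}}$ is
Zariski open and dense, and each $p_n$ is smooth over it, of relative dimension
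$g-1-2d$.
\end{lem}
\begin{proof}
Let $S\subset N$ and $0\neq t\in\mH^0(S^2)$. If $t$ is the square of a section
of $S$, then $N$ has a non-zero section, and so does its pull back to any
double cover. Otherwise the normalisation of the curve $x^2=t$ in $\Tot_C(S)$
is a connected double cover on which $N$ acquires a non-zero section. In either
case $N$ is not $2$-rigid.

Let $S\in\Quot_d(N_f)$ have saturation $\overline S$. The kernel of $dp_n$ at
$S$ is $\Hom(S,N_f/S)$, and
\[
\chi(S,N_f/S)=g-1-2d=2n-b,\qquad
\Ext^1(S,N_f/S)\cong\mH^0(S\otimes\overline S)^\vee .
\]
So $S$ is a critical point of $p_n$ if and only if
$\mH^0(S\otimes\overline S)\neq0$. This implies $\mH^0(\overline S^2)\neq0$.
Conversely, a subbundle with $\mH^0(S^2)\neq0$ has degree $d\geq0\geq1-g$, so
it is a critical point of some $p_n$.

Hence the complement of $B^\vee_{\mathrm{vs}}$ is the union of the sets of
critical values of the proper maps $p_0,\dots,p_k$. It is closed, and by
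generic smoothness it is a proper subset.
\end{proof}

\begin{prop}\label{prop:lisse}
The cohomology sheaves of $\Eis_d$ are local systems on
$B^\vee_{\mathrm{vs}}$. For $f\in B^\vee_{\mathrm{vs}}$, we have
$\mcE_d\cong\IC(\Quot_d(N_f),\mcL)$.
\end{prop}
\begin{proof}
Stratify $R_n^\vee$ by the multiplicities of the defect. We claim that, near
each point, $R_n^\vee$ is analytically the product of the stratum and a slice,
with $\IC(R_n^\vee,\mcL)$ pulled back from the slice up to shift.

By Proposition \ref{prop:four}, we may use the coordinates \eqref{eq:coord}.
The resultant factorises over the points of $D$, so we may assume that $p=w^n$
at the given point. Let $e$ be the degree of the defect.

If $e=n$, the stratum consists of the pairs $((w-w_0)^n,0)$. This is a free
orbit of the group of translations, which preserves the resultant. The claim
follows in this case.

If $e<n$, let $r'$ be the Weierstrass polynomial of $r$ near $w=0$, which has
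degree $e$. The map $(p,r)\mapsto(r',\,p\bmod r')$ is a submersion to $R_e$.
It preserves the defect, and it preserves the resultant up to a unit. This
reduces the claim to the previous case.

Each stratum is parametrised by a configuration of points of $C$ together with
a point of defect zero in some $R_m^\vee$, namely the saturation. By Lemma
\ref{lem:vs}, $p_n$ is a submersion on each stratum over
$B^\vee_{\mathrm{vs}}$. By the claim and \cite[Proposition 5.4.4]{KS}, the
singular support of $\Eis_d$ over $B^\vee_{\mathrm{vs}}$ lies in the zero
section. This gives the first assertion.

The fibre $\Quot_d(N_f)$ is transverse to the strata, so it maps submersively
to each slice. This gives the second assertion.
\end{proof}

\subsection{A Chern class calculation}
We use the standard description of $\Quot_d(N)$ as a degeneracy locus over the
Jacobian; compare \cite[Chapter VII]{ACGH}.

\begin{lem}\label{lem:chern}
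If $N$ is very stable, then
\[
\chi(\Quot_d(N))=(-1)^{g-1}2^g\binom{2g-2}{g-1-2d}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:sym}, we may assume that $d\geq0$. Then $\Quot_d(N)$ is empty
or smooth of dimension $e=g-1-2d$, so we may also assume that $e\geq0$.

Using a Poincar\'e bundle normalised at a point of $C$, represent
$\dR\Gamma(N\otimes S^{-1})$ by a map of vector bundles $E_0\to E_1$ on
$\Pic^d(C)$. By Grothendieck--Riemann--Roch, $E_0-E_1$ has rank $-2d$ and total
Chern class $\exp(-2\theta)$, where $\int\theta^g=g!$. The Quot scheme is the
zero scheme of $\mcO(-1)\to E_1$ in $\bP(E_0)$, and it has the expected
dimension. With $\zeta=c_1(\mcO(1))$, its total Chern class is
\[
c\bigl((E_0-E_1)\otimes\mcO(1)\bigr)
=(1+\zeta)^{-2d}\exp\Bigl(\frac{-2\theta}{1+\zeta}\Bigr).
\]
The class $\zeta^m$ on $\Quot_d(N)$ pushes forward to $c_{m+2d+1}(E_1-E_0)$.
Hence
\[
\int_{\Quot_d(N)}\theta^j\zeta^{e-j}=\frac{2^{g-j}\,g!}{(g-j)!}.
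\]
We obtain
\[
\chi(\Quot_d(N))
=2^g\sum_{j=0}^e(-1)^j\binom gj\binom{-2d-j}{e-j}
=(-1)^e2^g\sum_{j=0}^e\binom gj\binom{g-2}{e-j},
\]
and Vandermonde's identity finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
By Lemma \ref{lem:vs}, $N=N_f$ for some $f\in B^\vee_{\mathrm{vs}}$. Since $N$
is $2$-rigid, $h^0(N)=0$ and $\epsilon=1$.

(1) In the class $[C]$, the moduli space is a Picard variety of $C$ lying over
a single point of the Chow variety. So the only non-zero invariant is
$n_{g,[C]}=1$. In the class $2[C]$, substitute Lemma \ref{lem:chern} into
Theorem \ref{thm:num}. The result agrees with Corollary \ref{cor:GW}.

(2) The perverse sheaf $\Four(P_n)$ is a summand of $\Eis_d$. By Proposition
\ref{prop:lisse}, its restriction to $B^\vee_{\mathrm{vs}}$ is a local system
placed in degree $-b$. By Lemma \ref{lem:stalk}, $G^i(N)$ lies in degree zero.
The stated isomorphism follows from Theorem \ref{thm:coh} and Proposition
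\ref{prop:lisse}.

(3) We first show that the monodromy group of $V$ is Zariski dense in the
symplectic group. The complement $B\setminus B^\circ$ is an irreducible
hypersurface, and its general point gives a spectral curve with one node. So
the monodromy group is generated by the transvections along a single orbit of
vanishing cycles. These cycles lie in $V$, as the monodromy fixes $\mH^1(C)$.
The loop $e^{i\vartheta}a$ acts on $V$ by $-1$. Hence $V$ has no invariants,
and the vanishing cycles span it. A group generated by symplectic transvections
along a spanning orbit is Zariski dense \cite[Section 4.4]{Del}.

For $n\leq k$, we have
$\wedge^nV=\wedge^n_{\mathrm{prim}}V\oplus\wedge^{n-2}V$, and the first summand
is irreducible by density. Put
\[
G^{k-n}_{\mathrm{prim}}(N_f)\coloneqq
\mH^*_c\bigl(B,\phi_f\IC(B,\wedge^n_{\mathrm{prim}}V)\bigr).
\]
By (F1), the transform of $\IC(B,\wedge^n_{\mathrm{prim}}V)$ is simple. Its
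restriction to $B^\vee_{\mathrm{vs}}$ is therefore zero or a shifted
irreducible local system. Lemma \ref{lem:stalk} identifies its fibres with the
spaces $G^{k-n}_{\mathrm{prim}}(N_f)$. \qed

\begin{ex}
Let $g=2$ and let $N$ be $2$-rigid. Then $\Quot_0(N)$ is a smooth curve of
Euler characteristic $-8$, and $G^{\pm1}(N)\cong\mH^1(\Quot_0(N),\mcL)$ has
dimension $8$. The space $G^0(N)$ has dimension $14$, and the other $G^i(N)$
vanish. Since $8q+14+8q^{-1}=8z-2$, we recover the values $n_3=8$ and $n_2=-2$
found in \cite{DK}.
\end{ex}

\appendix
\section{The Gromov--Witten side}\label{sec:GW}
Let $N$ be $2$-rigid, and put $u=2\sin(\lambda/2)$.

\begin{thm}[{\cite[Section 8]{BP08}}]\label{thm:BP}
Modulo $t^3$, the exponential of the left hand side of Conjecture \ref{conj}
for $\Tot_C(N)$ is
\[
1+u^{2g-2}\,t+u^{4g-4}\bigl((4-2u)^{g-1}+(4+2u)^{g-1}\bigr)t^2 .
\]
\end{thm}

Define $n^{\GW}_{h,r[C]}$ by requiring the identity in Conjecture \ref{conj}.
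The following form of these numbers is equivalent to the ones in
\cite{Li,Xing}.

\begin{cor}\label{cor:GW}
We have $\sum_hn^{\GW}_{h,[C]}z^h=z^g$, and
\[
\sum_hn^{\GW}_{h,2[C]}z^h
=2^gz^{2g-1}\sum_{d\in\bZ}\binom{2g-2}{g-1-2d}q^d
-\frac{z^{2g-1}+z^g(4-z)^{g-1}}2 .
\]
\end{cor}
\begin{proof}
Set $u=q^{1/2}+q^{-1/2}$, so that $u^2=z$ and $(2\sin\lambda)^2=z(4-z)$. The
first identity is the coefficient of $t$. In the coefficient of $t^2$, taking
the logarithm subtracts $z^{2g-2}/2$. Removing the term with $m=2$ subtracts
$z^{g-1}(4-z)^{g-1}/2$. By the binomial theorem,
\[
(4-2u)^{g-1}+(4+2u)^{g-1}=2^g\sum_d\binom{2g-2}{g-1-2d}q^d .
\]
Multiplying the resulting series by $z$ gives the second identity.
\end{proof}

\end{document}
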